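\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{hyp}{Hypothesis HL}

\title{Local laws in short intervals and adding fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove a local limit theorem for squarefree numbers in short intervals: if $H\to\infty$ and $H\leq\exp((\log X)^{1/8})$ then the number of squarefree integers in $(n,n+H]$, for random $n\leq X$, approaches a discrete Gaussian in total variation. On a uniform Hardy--Littlewood conjecture we show that Gallagher's Poisson law for primes holds in total variation for $H\leq \exp((\log X)^{1/30})$. The main ingredients are a multiscale smoothing argument and a bound for non-degenerate vanishing sums of fractions which is uniform in the number of summands. We also prove the conjecture of Bloom and Kuperberg on such sums, up to a factor $Q^\epsilon$, for polynomials over a large finite field.
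\end{abstract}
\maketitle

\section{Introduction}
The moments of an arithmetic count in a short interval are studied in order to learn its distribution. They give this distribution only at the scale of the standard deviation: a Gaussian limit theorem cannot tell us whether the count is ever odd. In this paper we determine the distribution at the scale of individual integers, in intervals far too long for inclusion--exclusion. We do this unconditionally for squarefree numbers and rough numbers, and on the Hardy--Littlewood conjecture for primes.

\subsection{Distribution of squarefree numbers}
Let $N(n)$ be the number of squarefree integers in $(n,n+H]$, where $n\leq X$ is chosen uniformly at random. Its mean is about $6H/\pi^2$. Hall \cite{Ha} proved that if $H\to\infty$ and $H\leq X^{2/9-\epsilon}$ then
\begin{equation}\label{eq-hall}
\frac1X\sum_{n\leq X}\Bigl(N(n)-\frac{6H}{\pi^2}\Bigr)^2\sim A\sqrt H,\qquad A=\frac{\zeta(3/2)}{\pi}\prod_p\Bigl(1-\frac3{p^2}+\frac2{p^3}\Bigr).
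\end{equation}
Nunes \cite{Nu} found nearly optimal bounds for the higher moments. Gorodetsky, Mangerel, and Rodgers \cite{GMR} evaluated these moments, and deduced that the normalised count converges weakly to a Gaussian when $H\to\infty$ and $H=X^{o(1)}$. We prove the corresponding local law.

\begin{theorem}\label{th-sqf}
If $H\to\infty$ and $H\leq \exp((\log X)^{1/8})$ then
\[\sum_{m\in\Z}\left\lvert \frac{\#\{n\leq X: N(n)=m\}}{X}-\frac{1}{\sqrt{2\pi A}\,H^{1/4}}\exp\Bigl(-\frac{(m-6H/\pi^2)^2}{2A\sqrt H}\Bigr)\right\rvert\to 0.\]
\end{theorem}

In other words, the Gaussian correctly predicts the probability that $N(n)$ lies in any set of integers, rather than only in an interval. For example, almost all $m$ within a bounded number of standard deviations of the mean occur with asymptotically the predicted frequency, and $N(n)$ is equidistributed modulo every $q=o(H^{1/4})$.

The pattern of squarefree numbers in $(n,n+H]$ depends on $n$ modulo $p^2$ for all $p$ up to about $\sqrt H$. Once $H>(\log X)^2$ the product of these moduli exceeds $X$, and they can no longer be treated as independent. Theorem~\ref{th-sqf} allows $H$ to exceed every power of $\log X$.

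\subsection{Distribution of primes}
Gallagher \cite{Ga} deduced from the Hardy--Littlewood conjecture that, for fixed $\lambda$, the number of primes in an interval of length $\lambda\log X$ has a Poisson distribution. For work with growing $\lambda$ and on lower order terms, see Kuperberg \cite{Ku}, Jha \cite{Jha}, and Freiberg \cite{Fr}. The usual way to detect an exact value of the count is inclusion--exclusion. This involves $k$-tuples of primes with $k$ at least about $\lambda$, and so cannot take the length past $(\log X)^2$. For longer intervals Montgomery and Soundararajan \cite{MS} obtained, conditionally, the Gaussian moments and hence weak convergence.

We assume the following uniform version of the Hardy--Littlewood conjecture in progressions. Here $\nu_p(\cD)$ counts the residue classes modulo $p$ which meet $\cD$.

\begin{hyp}
There is $\delta>0$ such that, uniformly for sets $\cD$ of $k\leq(\log x)^{1/3}$ integers in $[1,\exp((\log x)^{1/3})]$, squarefree $q\leq \exp((\log x)^{3/4})$, and all $r$,
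\[\sum_{\substack{n\leq x\\ n\equiv r\,(q)}}\prod_{d\in\cD}\Lambda(n+d)=\frac xq\prod_{p\mid q}\frac{1_{p\nmid\prod_{d\in\cD}(r+d)}}{(1-1/p)^k}\prod_{p\nmid q}\frac{1-\nu_p(\cD)/p}{(1-1/p)^k}+O(x^{1-\delta}).\]
\end{hyp}

\begin{theorem}\label{th-primes}
Assume Hypothesis HL, and let $Y=\lfloor X\exp(-(\log X)^{3/4})\rfloor$. If $1\leq H\leq\exp((\log X)^{1/30})$ and $\lambda=H/\log X$ then
\[\sum_{m\geq0}\left\lvert\frac{\#\{X<n\leq X+Y:\pi(n+H)-\pi(n)=m\}}{Y}-\frac{e^{-\lambda}\lambda^m}{m!}\right\rvert\ll\frac1{(\log X)^{1/150}}.\]
\end{theorem}

The restriction to $(X,X+Y]$ serves only to keep the density of the primes constant. Note that $\lambda$ may be vastly larger than the size of the tuples in the hypothesis. For reduced residues modulo a primorial, sampled from an initial segment of the period, no hypothesis is needed.

\begin{theorem}\label{th-rough}
Let $2\leq z\leq\exp(\sqrt{\log X})$ and $1\leq H\leq\exp((\log z)^{1/30})$. For random $n\leq X$, the number of integers in $(n,n+H]$ with no prime factor $p\leq z$ is within $O((\log z)^{-1/150})$ in total variation of a Poisson variable with mean $H\prod_{p\leq z}(1-1/p)$.
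\end{theorem}

\subsection{Adding fractions}
Moments of this kind are governed by solutions to
\begin{equation}\label{eq-frac}
\frac{a_1}{q_1}+\cdots+\frac{a_k}{q_k}=0.
\end{equation}
A solution is \emph{non-degenerate} if no non-empty proper subsum vanishes. Let $\eta=1/1000$, and let $\cF(D)$ be the set of fractions $a/(bd^2)$ in lowest terms with $bd$ squarefree and
\[1\leq |a|\leq D^{2\eta},\quad 1\leq b\leq D^\eta,\quad D^{1-\eta}\leq d\leq D^{1+\eta},\quad \omega(d)\leq\sqrt{\log D}.\]
For even $k$ there are roughly $D^{k/2}$ solutions which cancel in pairs. The arithmetic input to Theorem~\ref{th-sqf} is that there are far fewer non-degenerate ones.

\begin{theorem}\label{th-frac}
If $D$ is sufficiently large and $3\leq k\leq\exp((\log D)^{1/3})$ then \eqref{eq-frac} has at most $D^{0.48k}$ non-degenerate solutions with all summands in $\cF(D)$.
\end{theorem}

What matters is that the saving grows linearly in $k$ and holds uniformly. The closest earlier estimates concern fixed $k$:
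\begin{itemize}
\item For squarefree denominators, Montgomery and Vaughan \cite{MV} save about $H^{1/(7k)}$ in the off-diagonal part of the $k$th moment.
\item Bloom and Kuperberg \cite{BK} save about $H^{1/2}$ when $k$ is odd. They factor the denominators and fix the factors in a well-chosen order, each restricted by a congruence. We use the same device, but choose the order at random.
\item For square denominators, the saving in \cite{GMR} is $H^{c/k}$.
\end{itemize}

Bloom and Kuperberg \cite[Conjecture 1]{BK} conjectured, for odd $k$, that \eqref{eq-frac} has $\ll(\log Q)^{O(1)}n^{k-1}Q$ non-degenerate solutions with $|a_i|\leq n$ and $q_i\leq Q$. Such a bound is known for $k=3$ (see \cite{BK}), and by work of Heath-Brown \cite{HB} for $k=4$ and $n=1$. We cannot prove their conjecture, but we obtain its function field analogue for every $k$, with a loss that is small when the constant field is large. For a polynomial $a$ over a finite field $F$ write $|a|=|F|^{\deg a}$.

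\begin{theorem}\label{th-ff}
Let $k\geq3$, let $1\leq n\leq Q$ be powers of $|F|$ with $Q>1$, and put $\epsilon=k\log k/\log|F|$. The number of non-degenerate solutions to \eqref{eq-frac} with $a_i,q_i\in F[x]$, $|a_i|\leq n$, and $|q_i|\leq Q$ is
\[\ll_{k,F}(\log Q)^{k+1}n^{k-1}Q^{1+\epsilon}.\]
\end{theorem}

Theorems~\ref{th-frac} and \ref{th-ff} are proved in Section~\ref{sec-frac}, and the three local laws in Section~\ref{sec-local}. Section~\ref{sec-rem} describes what is left open. Throughout, $X$ and $H$ are integers, $e(x)=e^{2\pi ix}$, and $c,C>0$ denote absolute constants which may change from line to line.

\section{Non-degenerate sums of fractions}\label{sec-frac}

\subsection{Proof of Theorem~\ref{th-frac}}
Let $\alpha_i=a_i/(b_id_i^2)$, for $1\leq i\leq k$, be a non-degenerate solution, and let $I_p=\{i:p\mid d_i\}$. The $p$-adic valuation of $\alpha_i$ is $-2$ if $i\in I_p$, and is at least $-1$ otherwise. Hence
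\begin{equation}\label{eq-cong}
\sum_{i\in I_p}p^2\alpha_i\equiv0\pmod p,
\end{equation}
and in particular $|I_p|\neq1$. Given an ordering of the indices, write $d_i=u_iv_iw_i$, where $u_i$ is the product of those $p$ for which $i$ is the first element of $I_p$, and $v_i$ is the product of those for which $i$ is the last. Note that $\prod u_i=\prod v_i$. We will see that choosing $\alpha_i$ costs about $\max(1,u_i/v_i)$, so we look for an ordering which makes these ratios small.

\subsubsection{Step one: no two denominators are too close}
For $i\neq l$ let $g=g_{il}$ be the product of the primes with $I_p=\{i,l\}$. By \eqref{eq-cong} the denominator of $\alpha_i+\alpha_l$ divides
\[b_ib_l\,g\,(d_i/g)^2(d_l/g)^2\leq D^{4+6\eta}g^{-3}.\]
Since $k\geq3$, non-degeneracy gives $0<|\alpha_i+\alpha_l|\leq2D^{-2+4\eta}$. Therefore $g^3\leq 2D^{2+10\eta}$, and so $g_{il}\leq D^{2/3+4\eta}$.

\subsubsection{Step two: choosing the order}
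Order the indices uniformly at random, and fix $i$. For $p\mid d_i$ let $\epsilon_p$ be $1$, $-1$, or $0$ according as $p$ divides $u_i$, $v_i$, or $w_i$, so that $\log(u_i/v_i)=\sum_{p\mid d_i}\epsilon_p\log p$. If $\epsilon_p\epsilon_{p'}=1$ then $i$ is first or last in $I_p\cup I_{p'}$. This has probability at most $2/3$, unless $I_p=I_{p'}=\{i,l\}$ for some $l$. As $\prod_{l\neq i}g_{il}$ divides $d_i$, the mean square of $\log(u_i/v_i)$ is at most
\[\tfrac23(\log d_i)^2+\tfrac13(\log d_i)\max_{l\neq i}\log g_{il}\leq(0.95\log D)^2.\]
It follows that every solution has an ordering in which
\[\prod_i\max(1,u_i/v_i)=\exp\Bigl(\tfrac12\sum_i|\log(u_i/v_i)|\Bigr)\leq D^{0.475k}.\]

\subsubsection{Step three: counting}
At a cost of $k!$ we may assume that this is the natural ordering. At a further cost of $(C\log D)^k$ we fix, for each $i$, the least power of two $R_i\geq\max(1,u_i/v_i)$. Thus $\prod R_i\leq 2^kD^{0.475k}$.

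Let $\Omega=\sqrt{\log D}$, and suppose that $\alpha_1,\ldots,\alpha_{i-1}$ are known. There are at most $2D^{3\eta}$ choices for $a_i$ and $b_i$. Each of $v_i$ and $w_i$ is a product of at most $\Omega$ of the primes dividing $d_1\cdots d_{i-1}$, so together they have at most $(2k\Omega)^{2\Omega}$ choices. If $p\mid v_i$ then the only unknown left in \eqref{eq-cong} is $u_i$, and $u_i^2$ is determined modulo $p$. Hence $u_i$ lies in one of at most $2^\Omega$ classes modulo $v_i$, and since $u_i\leq R_iv_i$ it has at most $2^\Omega R_i$ choices. The number of solutions is therefore at most
\[\bigl(Ck(\log D)(2k\Omega)^{3\Omega}D^{0.475+3\eta}\bigr)^k\leq D^{0.48k},\]
since $(2k\Omega)^{3\Omega}=\exp(O((\log D)^{5/6}))$.\qed

\subsection{Proof of Theorem~\ref{th-ff}}
We show that, once $q_1,a_2,\ldots,a_k$ and a little more data are fixed, a solution cannot move in a family. The argument is a non-archimedean form of Zalcman's rescaling lemma \cite{Za}, or equivalently a simple case of Mori's bend and break \cite{Mo}.

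Let $Q=|F|^D$, and choose a finite extension $K$ of $F$ with $2^kkD<|K|\ll_{k,F}D$. For each non-degenerate solution, the product of the $q_i$ and the numerators of all non-empty proper subsums has degree at most $2^kkD$. There is therefore some $x_0\in K$ at which none of these vanishes. We fix $x_0$, the polynomials $q_1,a_2,\ldots,a_k$, and the values at $x_0$ of $a_1,q_2,\ldots,q_k$. This costs $O_{k,F}(D^{k+1}n^{k-1}Q)$.

Expand $a_1,q_2,\ldots,q_k$ in powers of $x-x_0$. At most $kD$ coefficients are unknown, and the identity $\sum_ia_i\prod_{l\neq i}q_l=0$ imposes equations of degree at most $k$ on them. If these equations have finitely many solutions over $\overline F$, then by B\'ezout's theorem they have at most $k^{kD}=Q^\epsilon$, and we are done.

Otherwise the solution set contains an irreducible affine curve. Some unknown coefficient is non-constant on this curve, and so has a pole at some place $v$ of its function field. Extend $v$ to an algebraic closure, and choose $\tau$ with
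\[v(\tau)=\max\bigl(-v(\beta)/j\bigr)>0,\]
the maximum being over $j\geq1$ and all unknown coefficients $\beta$ of $(x-x_0)^j$. After the substitution $x=x_0+\tau s$ all the polynomials have $v$-integral coefficients, and we may reduce them. The fixed polynomials reduce to their values at $x_0$. The others reduce to $\bar a_1,\bar q_2,\ldots,\bar q_k\in\overline F[s]$, which take the prescribed values at $s=0$ and, by the choice of $\tau$, are not all constant. We have
\[\frac{\bar a_1(s)}{q_1(x_0)}+\sum_{i\geq2}\frac{a_i(x_0)}{\bar q_i(s)}=0.\]
The sum over $i\geq 2$ is regular at $s=\infty$, so $\bar a_1$ is constant, and hence some $\bar q_i$ is not. Evaluating at $s=\infty$ removes the terms with $\bar q_i$ non-constant. What remains is a non-empty proper subsum of $\sum a_i(x_0)/q_i(x_0)$ which vanishes, contrary to the choice of $x_0$.\qed

\section{Local laws}\label{sec-local}
Let $f$ be the indicator function of a set of positive integers, and let $\E$ denote the average over $n$ in an interval of $Y$ positive integers. Put
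\[N(n)=\sum_{1\leq m\leq H}f(n+m),\qquad P(m)=\E\,1_{N(n)=m},\]
and, for $0\leq t\leq H$,
\[Z_t(n)=N(n+t)-N(n)=\sum_{1\leq m\leq t}\bigl(f(n+H+m)-f(n+m)\bigr).\]
For $\nu:\Z\to\mathbb R$ we write $\widehat\nu(\theta)=\sum_m\nu(m)e(m\theta)$. We always assume $|\theta|\leq1/2$.

\subsection{Sliding the interval}
To illustrate the idea, consider the parity of $N$. Shifting $n$ barely changes the average, so van der Corput's inequality gives
\[\bigl|\E(-1)^{N}\bigr|^2\ll\frac1T\sum_{0\leq t<T}\bigl|\E(-1)^{Z_t}\bigr|+\frac TY.\]
(Tao \cite{Tao} treats the parity of $\pi(n)$ in a similar way.) The right-hand side involves only intervals of length at most $T$, however large $H$ is. The saving is small, though, and would be lost if we applied Plancherel's theorem over the whole range of $N$.

We therefore apply Plancherel's theorem before averaging over $n$, using the fact that the path $t\mapsto N(n+t)$ visits only a short range of values. This is the Fourier approach to local times due to Berman \cite{Be}. Each choice of $T$ shows that $P$ is smooth at one scale, and we add up the errors over all scales.

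Fix a smooth even function $\chi$ with $1_{[-1/2,1/2]}\leq\chi\leq1_{[-1,1]}$. For $s=1,2,4,\ldots$ define $K_s:\Z\to\mathbb R$ by $\widehat{K_s}(\theta)=\chi(s\theta)$. Then $K_1$ is the unit mass at $0$, and for $s\geq 2$ we have $K_s(m)=s^{-1}\int\chi(u)e(-mu/s)\,du$. Thus
\begin{equation}\label{eq-kernel}
\sum_mK_s(m)=1\quad\textrm{and}\quad\sum_m|K_s(m)|(1+m^2/s^2)\ll1.
\end{equation}

\begin{lemma}\label{lem-planch}
Let $\psi$ be $K_s$ or $K_s-K_{2s}$, let $V\geq s$, and let $\delta>0$. Let $\nu:\Z\to\mathbb R$ and $m_0\in\mathbb R$ possibly depend on $n$, with $\|\nu\|_1\ll1$. Suppose that $\E\sum_m|\nu(m)|(m-m_0)^2\ll V^2$, and that $\E|\widehat\nu(\theta)|^2\ll\delta$ whenever $\widehat\psi(\theta)\neq0$. Then
\[\E\|\nu*\psi\|_1\ll(V\delta/s)^{2/5}.\]
\end{lemma}
\begin{proof}
We may assume that $V\delta/s\leq1$. Plancherel's theorem gives $\E\|\nu*\psi\|_2^2\ll\delta/s$, and \eqref{eq-kernel} gives $\E\sum_m|\nu*\psi(m)|(m-m_0)^2\ll V^2$. For $U\geq 1$ we use the first bound and the Cauchy--Schwarz inequality when $|m-m_0|\leq U$, and the second bound otherwise. This yields
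\[\E\|\nu*\psi\|_1\ll(U\delta/s)^{1/2}+V^2/U^2,\]
and we take $U=V(V\delta/s)^{-1/5}$.
\end{proof}

\begin{lemma}\label{lem-slide}
Let $1\leq T\leq H$ be an integer, let $V\geq s$, and let $\delta\geq T/Y$. Suppose that $\E Z_t^2\ll V^2$ for $0\leq t<T$, and that
\[\frac1T\sum_{0\leq t<T}|\E\,e(\theta Z_t)|\ll\delta\quad\textrm{whenever}\quad\frac1{4s}\leq|\theta|\leq\frac1s.\]
Then $\|P*K_s-P*K_{2s}\|_1\ll(V\delta/s)^{2/5}$.
\end{lemma}
\begin{proof}
Again we may assume that $V\delta/s\leq1$. Let $\nu(m)$ be the proportion of $0\leq t<T$ with $N(n+t)=m$, and let $m_0=N(n)$. Then $\E\sum_m\nu(m)(m-m_0)^2\ll V^2$. Shifting $n$ by less than $T$ changes the average of a bounded function by $O(T/Y)$. Hence $\|\E\nu-P\|_1\ll T/Y$ and
\[\E|\widehat\nu(\theta)|^2=\frac1{T^2}\sum_{t,t'}\E\,e\bigl(\theta N(n+t)-\theta N(n+t')\bigr)\ll\frac1T\sum_{0\leq t<T}|\E\,e(\theta Z_t)|+\frac TY.\]
The result now follows from Lemma~\ref{lem-planch} with $\psi=K_s-K_{2s}$.
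\end{proof}

\subsection{Proof of Theorem~\ref{th-sqf}}
Here $f=\mu^2$, the average is over $n\leq X$, and $H$ is large with $(\log H)^8\leq\log X$. We need two facts about $Z_t$:
\begin{enumerate}
\item its characteristic function is Gaussian, with a saving of a large power of $\log t$, somewhat beyond the natural range; and
\item it is never much less random than expected. This needs proof, since the two ends of the interval are strongly correlated when $H$ has many square factors.
\end{enumerate}

\subsubsection{The model}
Let $\M$ denote the mean over a uniformly random profinite integer $n$, for which the classes $n\bmod p^2$ are independent. We put $f(n)=1$ if no $p^2$ divides $n$, and $f(n)=0$ otherwise. For $1\leq m,m'\leq2H$ and any class $r\bmod q$,
\begin{equation}\label{eq-pair}
(\E-\M)\,f(n+m)f(n+m')1_{n\equiv r\,(q)}\ll X^{-1/5}.
\end{equation}
Indeed, write $f(n)=\sum_{d^2\mid n}\mu(d)$ in both factors. Discarding $d>X^{1/4}$ costs $X^{-1/4+o(1)}$ in either average, and each of the at most $X^{1/2}$ remaining terms counts at most one residue class.

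Multiplying the Fourier expansions of the functions $1_{p^2\nmid n}$, we see that $f$ has Fourier coefficient $\frac6{\pi^2}\prod_{p\mid bd}\frac{-1}{p^2-1}$ at a reduced fraction $\alpha=a/(bd^2)$ with $bd$ squarefree, and has no other frequencies. This coefficient has modulus at most $(bd)^{-2}$.

Let $Z$ denote either $Z_t$ with $1\leq t\leq H$, or $N-6H/\pi^2$, in which case we set $t=H$. Write $D=\sqrt t$, $L=\log t$, and $\sigma^2=\M Z^2$. In the model $Z=\sum c_\alpha e(\alpha n)$, summed over non-zero $\alpha\in(-\frac12,\frac12]$, where
\[|c_\alpha|\leq\frac{\min(2t,1/|\alpha|)}{(bd)^2}\leq\frac1{b|a|}\quad\textrm{and so}\quad\sum_a|c_{a/(bd^2)}|^2\ll\frac{\min(1,D^2/d^2)}{b^2}.\]
It follows that $\sigma^2\ll D$. For large $t$ let $Z^\flat$ be the part of the sum with $\alpha\in\cF(D)$. The fractions which violate one of the size conditions defining $\cF(D)$ contribute $O(D^{1-\eta})$ to $\sum|c_\alpha|^2$. Those with $\omega(d)>\sqrt{\log D}$ contribute
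\[\ll 2^{-\sqrt{\log D}}\sum_d2^{\omega(d)}\min(1,D^2/d^2)\ll DL^{-50}.\]
Since $t=X^{o(1)}$, we can expand the squares and use \eqref{eq-pair} to transfer these estimates to $\E$. Thus
\begin{equation}\label{eq-L2}
\E Z^2=\sigma^2+O(1)\ll D\quad\textrm{and}\quad(\E+\M)(Z-Z^\flat)^2\ll DL^{-50}.
\end{equation}

\subsubsection{The Gaussian range}
\begin{lemma}\label{lem-gauss}
If $t$ is large and $\theta^2\sqrt t\leq L^6$ then
\[\E\,e(\theta Z)=\exp(-2\pi^2\sigma^2\theta^2)+O(L^{-20}).\]
\end{lemma}
\begin{proof}
By \eqref{eq-L2} we may replace $Z$ by $Z^\flat$, and $\sigma^2$ by $\sigma_\flat^2=\M(Z^\flat)^2$. Write
\[Z^\flat=\sum_\alpha2|c_\alpha|\cos(2\pi\alpha n+\phi_\alpha),\]
where $\alpha$ now runs over the positive elements of $\cF(D)$. We use the classical Bessel expansion
\[e^{2x\cos\phi}=\sum_{j\in\Z}I_j(2x)e^{ij\phi},\qquad I_j(2x)=\sum_{r\geq0}\frac{x^{|j|+2r}}{r!\,(|j|+r)!}.\]
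This gives, for complex $z$,
\[\M e^{zZ^\flat}=\sum_{\mathbf j}\prod_\alpha I_{j_\alpha}(2z|c_\alpha|)e^{ij_\alpha\phi_\alpha},\]
summed over the integer vectors $\mathbf j$ with $\sum j_\alpha\alpha\in\Z$. Let $k$ be the least even integer exceeding $L^{13/2}$, and let $G(z)$ be the part of this sum with $\sum|j_\alpha|\leq k$. Then $G(z)$ and $\M e^{zZ^\flat}$ have the same Taylor coefficients up to degree $k$. In $G$ every $\mathbf j$ has $\sum j_\alpha\alpha=0$, since $kD^{-2+4\eta}<1$.

Put $z_0=2\pi i\theta$, and suppose that $|z|\leq3|z_0|\ll L^3D^{-1/2}$. The term $\mathbf j=0$ is
\[G_0(z)=\prod_\alpha I_0(2z|c_\alpha|)=\exp\bigl(\sigma_\flat^2z^2/2+O(|z|^4D)\bigr).\]
Any other $\mathbf j$ describes a vanishing sum of elements of $\cF(D)$, no two of which cancel. This splits into non-degenerate sums, each of length at least $3$, and these determine $\mathbf j$. For small $x$ we have $|I_j(2x)/I_0(2x)|\leq|2x|^{|j|}$. Theorem~\ref{th-frac} therefore gives
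\[\Bigl|\frac{G(z)}{G_0(z)}-1\Bigr|\leq\sum_{r\geq1}\Bigl(\sum_{3\leq l\leq k}(2|z|D^{0.48})^l\Bigr)^r\ll D^{-1/20}.\]
Hence $G(z)=e^{\sigma_\flat^2z^2/2}(1+O(D^{-1/20}))$ throughout this disc.

By Cauchy's inequality, the term of degree $l$ in the Taylor series for $G(z_0)$ is at most $3^{-l}e^{O(L^6)}$ in modulus. Consequently
\[G(z_0)=\sum_{l<k}\frac{z_0^l\,\M(Z^\flat)^l}{l!}+O(2^{-k})\quad\textrm{and}\quad\frac{|z_0|^k\,\M(Z^\flat)^k}{k!}\ll2^{-k}.\]
For $l\leq k$ the function $(Z^\flat)^l$ is a sum of at most $t^k$ exponentials, with coefficients of modulus at most $1$ and periods at most $t^{2k}$. As $t^{3k}=X^{o(1)}$, we may replace $\M$ by $\E$ with error $O(X^{-1/2})$. Finally, the inequality
\begin{equation}\label{eq-taylor}
\Bigl|e^{ix}-\sum_{l<k}\frac{(ix)^l}{l!}\Bigr|\leq\frac{x^k}{k!}\qquad(x\textrm{ real},\ k\textrm{ even})
\end{equation}
shows that $\E\,e(\theta Z^\flat)=G(z_0)+O(2^{-k}+X^{-1/2})$, as required.
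\end{proof}

\subsubsection{Randomness from large primes}
\begin{lemma}\label{lem-noise}
If $(\log H)^3\leq t\leq H$ then $\M Z_t^2\gg\sqrt t/L^3$ and, for all $|\theta|\leq 1/2$,
\[\M\,e(\theta Z_t)\ll\exp(-c\theta^2\sqrt t/L^3)+t^{-1/3}.\]
\end{lemma}
\begin{proof}
Let $J=\{1,\ldots,t\}$ and $J'=J+H$, and let $\cP$ be the set of primes in $(2\sqrt t,4\sqrt t]$. We condition on $n\bmod\ell^2$ for all primes $\ell\notin\cP$. Let $\cS$ be the set of $m\in J\cup J'$ such that no such $\ell^2$ divides $n+m$. For $p\in\cP$ let
\[E_p=\{m\in\cS:p^2\mid n+m\}.\]
These random sets are independent, and each has at most two elements.

By Markov's inequality, outside an event of probability $O(t^{-1/2})$, at most $t^{3/4}$ of the $m\in J$ have $n+m$ divisible by the square of a prime exceeding $t^{3/4}$. We discard this event. Let $\ell\leq L$ be prime, and consider any class of $m\bmod\ell^2$ other than $-n$. Since $\sum_pp^{-2}<0.46$, the number of elements of $\cS\cap J$ in this class is at least
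\begin{equation}\label{eq-class}
\frac t{\ell^2}\Bigl(1-\sum_p\frac1{p^2}\Bigr)-O(t^{3/4})\geq\frac t{2L^2}.
\end{equation}

We claim that, for all but $O(t^{1/3})$ primes $p\in\cP$, the set $E_p$ is a singleton with probability $\gg L^{-2}$. Two elements of $J\cup J'$ which are congruent modulo $p^2$ must differ by a multiple $h$ of $p^2$ lying in $(H-t,H+t)$, and there is at most one such $h$. If there is none, the claim follows from \eqref{eq-class}. If there is one, and $\ell^2\nmid h$ for some prime $\ell\leq L$, we apply \eqref{eq-class} to the class $-n-h\bmod\ell^2$. Each $m$ counted has $m+h\notin\cS$, so $E_p=\{m\}$ with probability $p^{-2}\gg1/t$, and the claim follows again. Finally, $\prod_{\ell\leq L}\ell^2=t^{2+o(1)}$, so at most one integer in $(H-t,H+t)$ is divisible by every such $\ell^2$. This integer has $O(\log H)=O(t^{1/3})$ prime factors, which proves the claim.

Each $E_p$ is non-empty with probability at most $2t/p^2\leq1/2$. We may therefore generate it in two stages: first draw a set $E_p'$, giving each non-empty value twice its probability for $E_p$, and then toss a fair coin to decide whether $E_p=E_p'$ or $E_p=\emptyset$. Call $p$ \emph{isolated} if $E_p'$ is a singleton disjoint from all the other $E'_{p'}$, and let $R$ be the number of isolated primes.

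A given $m$ lies in one of the other sets with probability at most $\sum_{p\in\cP}2/p^2\leq1/2$. As $|\cP|\asymp\sqrt t/L$, the mean of $R$ is $\gg\sqrt t/L^3$. Changing one $E_p'$ changes $R$ by $O(1)$, so the variance of $R$ is $O(\sqrt t)$ by the Efron--Stein inequality. Hence $R\gg\sqrt t/L^3$ outside an event of probability $O(t^{-1/3})$.

Now condition on everything except the coins of the isolated primes. Then $Z_t$ is a constant plus a signed sum of $R$ independent fair bits. Its variance is $R/4$, and its characteristic function has modulus $|\cos\pi\theta|^R\leq e^{-\theta^2R}$. Both assertions follow.
\end{proof}

\subsubsection{Summing over scales}
Let $T(s)=\lfloor s^4(\log s)^{12}\rfloor$. Let $s_0$ be the least power of two exceeding $(\log H)^{5/4}$, and let $S$ be the least power of two with $T(S)>H$, so that $S\asymp H^{1/4}(\log H)^{-3}$. We apply Lemma~\ref{lem-slide} to each power of two $s<S$. By \eqref{eq-L2} we may always take $V=T^{1/4}$.

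Suppose first that $s_0\leq s<S$, and take $T=T(s)$. If $s^4\leq t<T$ and $\frac1{4s}\leq|\theta|\leq\frac1s$ then Lemmas~\ref{lem-gauss} and \ref{lem-noise} both apply, and give
\[\E\,e(\theta Z_t)\ll\exp\Bigl(-\frac{c\sqrt t}{s^2(\log s)^3}\Bigr)+(\log s)^{-20}.\]
The first term sums over $t$ to $O(s^4(\log s)^6)$, and we bound the terms $t<s^4$ trivially. We may thus take $\delta=(\log s)^{-6}$, and we obtain
\[\|P*K_s-P*K_{2s}\|_1\ll(\log s)^{-6/5}.\]
The sum of these errors over powers of two is $O((\log s_0)^{-1/5})$.

Suppose next that $s<s_0$, and take $T=T(s_0)=(\log H)^{5+o(1)}$. Let $y=\frac15\log X$. Under either $\E$ or $\M$, the probability that one of the $2t$ integers involved in $Z_t$ is divisible by $p^2$ for some $p>y$ is $O(t/y)$. Apart from this, $Z_t$ depends only on $n$ modulo $\prod_{p\leq y}p^2\leq\sqrt X$. Hence
\[(\E-\M)\,e(\theta Z_t)\ll T/\log X\ll T^{-1/3}.\]
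We use Lemma~\ref{lem-noise} for $t\geq(\log H)^3$ and the trivial bound otherwise. This allows $\delta=s^4(\log s_0)^6/T+T^{-1/3}$, for which
\[V\delta/s\ll(s/s_0)^3(\log s_0)^{-3}+T^{-1/12}/s.\]
These scales therefore contribute $O((\log s_0)^{-6/5})$ in total. Since $P*K_1=P$, we have shown that
\[\|P-P*K_S\|_1\ll(\log\log H)^{-1/5}.\]

It remains to identify $P*K_S$. Let $m_0=6H/\pi^2$ and $\sigma^2=\M(N-m_0)^2$, so that $\sigma^2\sim A\sqrt H$ by \eqref{eq-hall} and \eqref{eq-L2}. Let
\[\gamma(m)=(2\pi\sigma^2)^{-1/2}e^{-(m-m_0)^2/2\sigma^2}.\]
Poisson summation gives $\widehat\gamma(\theta)=e(m_0\theta)e^{-2\pi^2\sigma^2\theta^2}+O(e^{-\sigma^2})$. If $|\theta|\leq1/S$ then $\theta^2\sqrt H\leq(\log H)^6$, and so $\widehat P(\theta)-\widehat\gamma(\theta)\ll(\log H)^{-20}$ by Lemma~\ref{lem-gauss}. Lemma~\ref{lem-planch}, with $\nu=P-\gamma$ and $V=H^{1/4}$, now gives $\|(P-\gamma)*K_S\|_1=o(1)$.

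A unit shift changes $\gamma$ by $O(1/\sigma)$ in $\ell^1$, so $\|\gamma*K_S-\gamma\|_1\ll S/\sigma=o(1)$ by \eqref{eq-kernel}. Therefore $\|P-\gamma\|_1=o(1)$. Replacing $\sigma^2$ by $A\sqrt H$ changes $\gamma$ by $o(1)$ in $\ell^1$, and Theorem~\ref{th-sqf} follows.\qed

\subsection{Proof of Theorems~\ref{th-primes} and \ref{th-rough}}
For the primes let $\rho=1/\log X$, and for rough numbers let $\rho=\prod_{p\leq z}(1-1/p)$. We may assume that $\rho$ is small. In this subsection we put
\[L=\rho^{-1/30},\quad y=\exp(L^{10}),\quad W=\prod_{p\leq y}p,\quad g(n)=\rho\frac W{\phi(W)}1_{\gcd(n,W)=1}.\]
Thus $H\leq e^L$ and $0\leq g\ll L^{-20}$. Let $k$ be the largest even integer not exceeding $L^8$. We will use moments of order up to $k$, but only after subtracting $g$ from $f$. This removes the rare irregularities caused by small primes, of the kind found by Maier \cite{Ma}, which would otherwise spoil moments of such high order.

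\subsubsection{Step one: correlations}
Let $\cD\subseteq\{1,\ldots,2H\}$ with $|\cD|\leq k$, and let $q\mid W$ with $q\leq\exp(2L^{20})$. We claim that in both cases
\begin{equation}\label{eq-corr}
\E\,1_{n\equiv r\,(q)}\prod_{d\in\cD}f(n+d)=\kappa(\cD)\,\M\,1_{n\equiv r\,(q)}\prod_{d\in\cD}g(n+d)+O(e^{-L^{21}}),
\end{equation}
where $\kappa(\cD)=1+O(y^{-1/2})$ does not depend on $q$ or $r$.

For the primes this follows from Hypothesis HL at $x=X$ and $x=X+Y$, with
\[\kappa(\cD)=\prod_{p>y}(1-|\cD|/p)(1-1/p)^{-|\cD|}.\]
Here we use that $\rho\Lambda=f+O(Y/X)$ in the relevant range, apart from a negligible number of prime powers, and that $L^{21}=(\log X)^{7/10}$.

For rough numbers, \eqref{eq-corr} holds exactly with $\M$ in place of $\E$, the product defining $\kappa$ now running over $y<p\leq z$. To pass to $\E$, let $\omega$ be the number of primes $p\leq z$ dividing $\prod_{d\in\cD}(n+d)$, and use the Bonferroni inequality
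\begin{equation}\label{eq-bonf}
\Bigl|1_{\omega=0}-\sum_{j<u}(-1)^j\binom\omega j\Bigr|\leq\binom\omega u
\end{equation}
with $u=\lceil L^{22}\rceil$. Each $\binom\omega j$ with $j\leq u$ is a sum of at most $(kz)^u=X^{o(1)}$ indicator functions of residue classes. Moreover $\M\binom\omega u\leq(k\sum_{p\leq z}1/p)^u/u!\leq e^{-u}$. This proves \eqref{eq-corr}.

We next insert the condition that $\prod_{d\in\cD'}(n+d)$ is coprime to $W$, where $\cD'$ is another such set. We detect this by \eqref{eq-bonf}, with $\omega$ now counting the primes $p\leq y$ which divide this product, and with $u=\lceil L^{10}\rceil$. There are $\exp(O(L^{20}))$ residue classes, their moduli are at most $y^u\leq\exp(2L^{20})$, and $\M\binom\omega u\leq1/y$. Hence \eqref{eq-corr} (with $\cD=\emptyset$ for the remainder term) gives
\begin{equation}\label{eq-mixed}
\begin{split}
&\E\prod_{d\in\cD}f(n+d)\prod_{d\in\cD'}1_{\gcd(n+d,W)=1}\\
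&\qquad=\M\prod_{d\in\cD}g(n+d)\prod_{d\in\cD'}1_{\gcd(n+d,W)=1}+O(y^{-1/2}).
\end{split}
\end{equation}

This has a probabilistic meaning, in the spirit of the random sieve of Banks, Ford, and Tao \cite{BFT}. Given $n$, let $\tilde f(m)\in\{0,1\}$ be independent with means $g(n+m)$, and let $\M$ include the average over $\tilde f$. Since $f^2=f$ and $g$ is a multiple of an indicator function, \eqref{eq-mixed} has the following consequence. Any monomial of degree at most $k$ in the $f(n+m)$ and $g(n+m)$, where $1\leq m\leq2H$, has the same mean as its counterpart in $\tilde f(m)$ and $g(n+m)$, up to $O(y^{-1/2})$.

\subsubsection{Step two: characteristic functions}
Let $Z=\sum_mw(m)f(n+m)$ denote either $Z_t$ with $1\leq t\leq H$, or $N$, in which case we set $t=H$. Thus $w$ is supported on one or two disjoint intervals of length $t$, and is constantly $1$ or $-1$ on each.

\begin{lemma}\label{lem-poisson}
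We have $\E(Z-\rho\sum_mw(m))^2\ll\rho t$. If $\theta^2\rho t\leq L^6$ then
\[\E\,e(\theta Z)=\exp\Bigl(\rho\sum_m\bigl(e(\theta w(m))-1\bigr)\Bigr)+O(L^{-7}).\]
\end{lemma}
\begin{proof}
For each interval $J$ in the support of $w$, let $M_J=\sum_{m\in J}(g(n+m)-\rho)$. The number of reduced residues modulo $W$ in a random interval of length $t$ has variance $O(t\phi(W)/W)$, by \cite{MV}. Together with step one, this gives
\begin{equation}\label{eq-drift}
(\E+\M)M_J^2\ll\rho^2t\log y=\rho tL^{-20}.
\end{equation}
Let $B=\sum_mw(m)(f-g)(n+m)$, and let $\tilde B$ and $\tilde Z$ be the counterparts of $B$ and $Z$ in the model. By step one, for $l\leq k$,
\begin{equation}\label{eq-Bmom}
\E B^l-\M\tilde B^l\ll(4H)^ky^{-1/2}\ll y^{-1/3}.
\end{equation}
As $\M\tilde B^2\leq2\rho t$, the first assertion follows.

For any set $\cD\subseteq\{1,\ldots,2H\}$, of any size, we have
\[\M\prod_{d\in\cD}g(n+d)\leq\rho^{|\cD|}\prod_{p\leq2H}(1-1/p)^{-|\cD|}\leq(C\rho L)^{|\cD|},\]
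because the local factor at each $p>2H$ is at most $1$. Hence, for real $|x|\leq10$,
\[\M e^{x\tilde B}\leq\M\prod_{w(m)\neq0}\bigl(1+Cx^2g(n+m)\bigr)\leq\exp\bigl(O(x^2\rho tL)\bigr).\]
Taking $x=\pm6\pi\theta$ shows that $\M(2\pi\theta\tilde B)^k/k!\leq3^{-k}e^{O(L^7)}\ll2^{-k}$. By \eqref{eq-taylor} and \eqref{eq-Bmom}, therefore, $\E\,e(\theta B)=\M\,e(\theta\tilde B)+O(2^{-k})$. By \eqref{eq-drift} the mean of $|\theta M_J|$ is $O(L^{-7})$ under either average. Writing $\zeta_m=e(\theta w(m))-1$, we deduce that
\[\E\,e(\theta Z)=\M\,e(\theta\tilde Z)+O(L^{-7})=\M\prod_m\bigl(1+g(n+m)\zeta_m\bigr)+O(L^{-7}).\]
Both $1+g\zeta_m$ and $e^{g\zeta_m}$ have modulus at most $1$, and they differ by $O(g^2\theta^2)$. Replacing the product by $\exp(\sum_mg(n+m)\zeta_m)$ thus costs $O(\theta^2\rho tL^{-20})$ on average. Since $\Re\zeta_m\leq0$, replacing $g$ by $\rho$ in the exponent then costs $O(\sum_J|\theta M_J|)$, which has mean $O(L^{-7})$.
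\end{proof}

\subsubsection{Step three: summing over scales}
Let $\lambda=\rho H$, and let $S\geq 1$ be the least power of two with $L^6S^2>\lambda$. For each power of two $s<S$ we take $T=\lceil L^6s^2/\rho\rceil\leq H$ and $V=L^3s$. If $t<T$ and $\frac1{4s}\leq|\theta|\leq\frac1s$ then Lemma~\ref{lem-poisson} gives
\[\E Z_t^2\ll V^2\quad\textrm{and}\quad\E\,e(\theta Z_t)\ll\exp(-c\rho t/s^2)+L^{-7}.\]
Lemma~\ref{lem-slide} thus applies with $\delta=L^{-6}$, and gives an error of $O(L^{-6/5})$. There are $O(L)$ scales, and so $\|P-P*K_S\|_1\ll L^{-1/5}$.

Let $\gamma$ be the Poisson law with mean $\lambda$. For $|\theta|\leq1/S$, Lemma~\ref{lem-poisson} gives $\widehat P(\theta)-\widehat\gamma(\theta)\ll L^{-7}$. Lemma~\ref{lem-planch}, with $V=L^3S$, then shows that $\|(P-\gamma)*K_S\|_1\ll L^{-4}$. If $S=1$ then $\gamma*K_S=\gamma$. Otherwise $\lambda\gg L^6S^2$, and since $\gamma$ is unimodal with maximum $O(\lambda^{-1/2})$, we have $\|\gamma*K_S-\gamma\|_1\ll S/\sqrt\lambda\ll L^{-3}$. In either case
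\[\|P-\gamma\|_1\ll L^{-1/5}=\rho^{1/150},\]
which proves both theorems.\qed

\section{Further remarks}\label{sec-rem}

\subsection{Longer intervals}
We have not optimised the exponents $1/8$ and $1/30$, but the shape of the range is forced by the method. About $\log X/\log H$ moments are available, each scale costs a negative power of this number, and there are about $\log H$ scales. We expect the local laws to hold in the whole range where weak convergence is known.

\begin{conjecture}
Theorem~\ref{th-sqf}, and Theorem~\ref{th-primes} with error $o(1)$, hold whenever $H\to\infty$ and $H=X^{o(1)}$.
\end{conjecture}

For the primes this should be best possible, since the variance predicted in \cite{MS} is about $\lambda(1-\log H/\log X)$. Our theorems also allow a small proportion of exceptional values of $m$. We do not obtain an asymptotic for every individual $m$ near the mean, which would require much stronger control of rare intervals.

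\subsection{The conjecture of Bloom and Kuperberg}
The proof of Theorem~\ref{th-ff} bounds the solutions over $F$ by the solutions over $\overline F$. This is why the constant field must be large, and we know of no substitute over $\Z$, where the conjecture remains open. Theorem~\ref{th-ff} does show that, over function fields, no family of non-degenerate solutions has dimension larger than predicted by more than $O_k(1)$.

\begin{thebibliography}{99}
\bibitem{BFT} W. Banks, K. Ford, and T. Tao, \emph{Large prime gaps and probabilistic models}, Invent. Math. 233 (2023).
\bibitem{Be} S. M. Berman, \emph{Local times and sample function properties of stationary Gaussian processes}, Trans. Amer. Math. Soc. 137 (1969).
\bibitem{BK} T. F. Bloom and V. Kuperberg, \emph{Odd moments and adding fractions}, arXiv:2312.09021.
\bibitem{Fr} T. Freiberg, \emph{Biases in the distribution of primes in short intervals}, arXiv:2609.33692.
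\bibitem{Ga} P. X. Gallagher, \emph{On the distribution of primes in short intervals}, Mathematika 23 (1976).
\bibitem{GMR} O. Gorodetsky, A. P. Mangerel, and B. Rodgers, \emph{Squarefrees are Gaussian in short intervals}, J. Reine Angew. Math. 795 (2023).
\bibitem{Ha} R. R. Hall, \emph{Squarefree numbers on short intervals}, Mathematika 29 (1982).
\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on Cayley's cubic surface}, Bonner Math. Schriften 360 (2003).
\bibitem{Jha} A. Jha, \emph{The Poisson Tail Conjecture for primes in short intervals}, arXiv:2605.23014.
\bibitem{Ku} V. Kuperberg, \emph{Sums of singular series with large sets and the tail of the distribution of primes}, Q. J. Math. 74 (2023).
\bibitem{Ma} H. Maier, \emph{Primes in short intervals}, Michigan Math. J. 32 (1985).
\bibitem{MS} H. L. Montgomery and K. Soundararajan, \emph{Primes in short intervals}, Comm. Math. Phys. 252 (2004).
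\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{On the distribution of reduced residues}, Ann. of Math. 123 (1986).
\bibitem{Mo} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).
\bibitem{Nu} R. M. Nunes, \emph{Moments of the distribution of $k$-free numbers in short intervals and arithmetic progressions}, Bull. Lond. Math. Soc. 54 (2022).
\bibitem{Tao} T. Tao, \emph{The convergence of an alternating series of Erd\H{o}s, assuming the Hardy--Littlewood prime tuples conjecture}, Comm. Amer. Math. Soc. 4 (2024).
\bibitem{Za} L. Zalcman, \emph{A heuristic principle in complex function theory}, Amer. Math. Monthly 82 (1975).
\end{thebibliography}

\end{document}
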